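\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\proofsubsection}[1]{\par\smallskip\noindent{\sl #1.}}
\let\ve=\varepsilon
\def\gB{\mathfrak{B}}
\def\gE{\mathfrak{E}}
\def\Ocal{\mathcal{O}}
\def\Z{\mathbb{Z}}
\def\bh{\mathbf{h}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}

\title[The $k$-tuple conjecture for sums of two squares]
{The $k$-tuple conjecture for sums of two squares holds for almost all tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11N25, Secondary: 11E25, 11N36, 11N37}
\keywords{Sums of two squares, $k$-tuple conjecture, Brun--Hooley sieve}

\begin{document}

\begin{abstract}
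The $k$-tuple conjecture for sums of two squares predicts that, barring
congruence obstructions, $n+h_1,\dots,n+h_k$ are all sums of two squares for
infinitely many~$n$. For every $k$, we prove this for all but
$\Ocal_k(H^{k-1})$ of the admissible tuples in $[1,H]^k$, hence for $100\%$ of
them. More precisely, the first two shifts may be chosen freely, and each later
one has only to avoid a set of fewer than $C(k)$ integers determined by the
earlier ones. The number of solutions $n\le x$ is then at least
$x/(\log x)^{C(k)}$ for arbitrarily large~$x$. We prove a similar statement in
which $n$ is required to be prime.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and results}

In 1908, E.~Landau \cite{Landau} showed that the number of sums of two squares
up to~$x$ is asymptotic to a constant times $x/\sqrt{\log x}$. This sequence is
cut out by a sieve of dimension $1/2$, and the classical questions on primes
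have counterparts for it. The counterpart of the twin prime problem is
tractable, because the pair correlation of the representation function can be
computed, as T.~Estermann \cite{Estermann} found in 1932. In 1974, C.~Hooley
\cite{HooleyIII} and K.-H.~Indlekofer \cite{Indlekofer} obtained a lower bound
of the right order $x/\log x$ for the number of $n\le x$ such that $n$ and $n+1$
are sums of two squares. A year earlier, Hooley \cite{HooleyII} had answered a
question of J.E.~Littlewood by showing, through ternary quadratic forms, that
every pattern of three integers occurs infinitely often. The conjecture for
patterns of any length~$k$ was formulated, with an asymptotic formula, by
T.~Freiberg, P.~Kurlberg \& L.~Rosenzweig \cite{FKR}. The recent account of
T.~Freiberg \cite{Freiberg} records it, for $k\ge4$, as known only for special
patterns, such as those of A.~Choudhry \& B.~Maji \cite{ChoudhryMaji}.

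With two free variables the circle method is available. O.~Ramar\'e \&
G.K.~Viswanadham \cite{RV} use it to solve a ternary additive problem in sums of
two squares, where the regularity of one summand allows the other two to come
from arbitrary dense subsets. Our aim is to exploit a similar phenomenon with a
single free variable. On a suitable sifted set, a large but bounded supply of
shifts almost always contains a sum of two squares, so it is compatible with any
other condition that is not too rare. Iterating this gives the $k$-tuple
conjecture, for every $k$, outside a small set of tuples.

Throughout, $\gE$ is the set of positive integers that are sums of two squares,
$\chi$ is the non-principal character modulo~$4$, and $v_p$ is the $p$-adic
valuation. Haar measure on $\Z_p$ has total mass~$1$. As in \cite{RV}, we write
$a\equiv b[q]$ for congruences and $f=\Ocal^*(g)$ for $|f|\le g$.

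\subsubsection*{The conjecture for almost all tuples}
Let $\gE_p$ be the set of non-zero $m\in\Z_p$ that are sums of two squares in
$\Z_p$. This imposes no condition when $p\equiv1[4]$. It means that $v_p(m)$ is
even when $p\equiv3[4]$, and that $2^{-v_2(m)}m\equiv1[4]$ when $p=2$. A tuple
$\bh=(h_1,\dots,h_k)\in\Z^k$ is \emph{admissible} if, for every prime $p$, there
is an $n\in\Z_p$ with $n+h_i\in\gE_p$ for all~$i$. This is equivalent to the
absence of congruence obstructions, see \cite[Theorem 3.2]{Freiberg}. We put
\begin{equation*}
  B(x;\bh)=\#\{1\le n\le x:\ n+h_1,\dots,n+h_k\in\gE\}
\end{equation*}
and call $\bh$ \emph{exceptional} if it is admissible and $B(x;\bh)$ is bounded.
The conjecture says that no tuple is exceptional.

\begin{thm}\label{Main}
Let $k\ge3$. For every finite set $\cH$ of integers, the number of exceptional
tuples in $\cH^k$ is $\Ocal_k(|\cH|^{k-1})$.
\end{thm}

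Every tuple of multiples of $4\prod_{p\le k+1}p$ is admissible, so $[1,H]^k$
contains $\gg_kH^k$ admissible tuples when $H$ is large. The conjecture
therefore holds for a proportion $1-\Ocal_k(1/H)$ of them. The implied constant
does not depend on~$\cH$, which may be as sparse as one likes.

In fact only boundedly many values of each shift have to be avoided.

\begin{thm}\label{Nested}
For every $k\ge3$ there is a constant $C=C(k)$ with the following property. To
each sequence of integers $(h_1,\dots,h_{i-1})$ with $3\le i\le k$, one can
attach a set $\cF(h_1,\dots,h_{i-1})$ of fewer than $C$ integers, in such a way
that every admissible $\bh$ with
\begin{equation*}
  h_1\ne h_2,\qquad h_i\notin\cF(h_1,\dots,h_{i-1})\quad(3\le i\le k)
\end{equation*}
satisfies $B(x;\bh)\ge x/(\log x)^C$ for arbitrarily large $x$.
\end{thm}

\subsubsection*{The number of solutions}
The lower bound is also available at every large scale.

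\begin{thm}\label{Count}
Let $k\ge3$, let $h_1\ne h_2$ be integers and let $\cH$ be a finite set of
integers. With $C=C(k)$ as above and for each large enough $x$, there are at
most $kC|\cH|^{k-3}$ choices of $(h_3,\dots,h_k)\in\cH^{k-2}$ for which $\bh$ is
admissible and $B(x;\bh)<x/(\log x)^C$.
\end{thm}

The conjectured order of $B(x;\bh)$ is $x/(\log x)^{k/2}$. Already for triples,
the best lower bound reported in \cite{Freiberg}, from a preprint of Iyer and
Claude, is a power of $x$ smaller than one. Theorem~\ref{Nested} gives
$x^{1-o(1)}$ triples $n,n+1,n+h$, for arbitrarily large $x$, for all but
finitely many~$h$.

\subsubsection*{Patterns that begin with a prime}
Let $\pi(x;\bh)$ count the primes $p\le x$ with $p+h_1,\dots,p+h_k\in\gE$. We
call $\bh$ \emph{prime-admissible} if its entries are non-zero and if each
$n\in\Z_p$ in the definition of admissibility can be taken to be a unit. Again a
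positive proportion of tuples have this property. The case $k=1$ goes back to
Yu.V.~Linnik \cite{Linnik} and H.~Iwaniec \cite{Iwaniec}.

\begin{thm}\label{Primes}
Let $k\ge1$ and let $\cH$ be a finite set of integers. For all but
$\Ocal_k(|\cH|^{k-1})$ prime-admissible $\bh\in\cH^k$, there are infinitely many
primes $p$ such that $p+h_1,\dots,p+h_k$ are all sums of two squares.
\end{thm}

\subsubsection*{Trees of shifts}
The four theorems above have a common source. A \emph{tree of type
$(K_1,\dots,K_m)$} is a non-empty set $\cT\subset\Z^m$ such that, for
$1\le i\le m$, each prefix of length $i-1$ of an element of $\cT$ extends in
exactly $K_i$ ways to a prefix of length~$i$. The $K_i$ integers that may follow
a given prefix form a \emph{bin of depth~$i$}. Different prefixes may have
unrelated bins. When all the $K_i$ are equal to $D$, we speak of a
\emph{$D$-tree}.

\begin{thm}\label{Tree}
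For every $m\ge1$ there is an integer $C$ such that the following holds for
every $C$-tree $\cT\subset\Z^m$.
\begin{enumerate}
\item[(a)] If $h'\ne h''$ and $(h',h'',\bh)$ is admissible for every
$\bh\in\cT$, then, for all large enough $x$,
\begin{equation*}
  \max_{\bh\in\cT}B(x;h',h'',\bh)\ge x/(\log x)^C.
\end{equation*}
\item[(b)] If every $\bh\in\cT$ is prime-admissible, then, for all large
enough~$x$,
\begin{equation*}
  \max_{\bh\in\cT}\pi(x;\bh)\ge x/(\log x)^C.
\end{equation*}
\end{enumerate}
\end{thm}

We derive Theorems~\ref{Main}--\ref{Primes} from it in Section~\ref{Pruning},
and complete its proof in Section~\ref{ProofTree}. Section~\ref{Primitive}
carries all the results over to the set $\gB$ studied in \cite{RV}, that of odd
sums of two coprime squares.

\subsubsection*{Sketching the proof of Theorem~\ref{Tree}}
\begin{enumerate}
\item We pass to a subtree whose shifts are admissible all together, and fix a
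residue class of $n$ that takes care of the small primes.
\item For each shift $h$ of depth $i$, we sift $n+h$ by the primes $\equiv3[4]$
up to $y^{1/M_i}$. Here $y$ is a small power of $x$ and $M_i$ is the number of
prefixes of length~$i$. The resulting set $\Omega$ can be counted accurately.
\item The sieve has dimension $1/2$, so $n+h$ lies in $\gE$ for a proportion
about $M_i^{-1/2}$ of $\Omega$. Suitably weighted, these events are nearly
independent in pairs. A bin much larger than $M_i^{1/2}$ thus contains a sum of
two squares for nearly every element of~$\Omega$.
\item When the $M_i$ grow fast enough, the elements of $\Omega$ for which some
bin fails are fewer than those with $n+h',n+h''\in\gE$, or with $n$ prime. For
the remaining ones we walk down the tree.
\end{enumerate}

\subsubsection*{What is borrowed}
The closest earlier work is that of O.~McGrath \cite{McGrath}, and the principle
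of steps (2) and (3) is his. He takes multiples of $4$ that are admissible in
the sense of primes, splits them into bins, gives more sieve power to the first
bins, and shows by a second moment that all the bins contain a sum of two
squares infinitely often. He builds on the Maynard--Tao sieve \cite{Maynard} and
on the damped representation function of Hooley \cite{HooleyI}. Bins were used
for primes by W.D.~Banks, T.~Freiberg \& J.~Maynard \cite{BFM}, and N.~Kimmel \&
V.~Kuperberg \cite{KK} developed McGrath's method further. Combined with a
hypergraph theorem of P.~Erd\H{o}s \cite{Erdos}, that method can already be made
to give a density-one statement under McGrath's congruence hypotheses, though we
have not seen this recorded. For primes, the Maynard--Tao theorem gives a
positive proportion of tuples, see \cite{GKKL}.

The additions made here are the use of trees, which yields boundedly many
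exceptions at each step, the treatment of all admissible tuples, the prescribed
pair or prime at the root, and the number of solutions. We also replace the
Maynard--Tao weights by the characteristic function of a sifted set, and
Hooley's function by a bounded one. Apart from Mertens' estimates, the proof
relies only on a theorem of D.I.~Tolev and, for part~(b), on the
Bombieri--Vinogradov theorem.

\subsubsection*{What remains open}
We do not prove the full conjecture. The constant $C$ is effective, though
enormous, but the proof does not locate the sets $\cF$, so it certifies no
individual tuple. Nor does it reach the conjectured power of $\log x$. In
particular we do not obtain $B(x;0,1,2)\gg x/(\log x)^{3/2}$.

\section{Pruning trees. Proof of Theorems~\ref{Main}--\ref{Primes}}
\label{Pruning}

\begin{lem}\label{prune}
Let $\cT\subset\Z^m$ be a $D$-tree and let $M\ge1$ be an integer. Every subset
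$\cX\subset\cT$ with $|\cX|>mMD^{m-1}$ contains an $M$-tree.
\end{lem}

\begin{proof}
This is clear for $m=1$. Let $m\ge2$. The prefixes of length $m-1$ of $\cT$ form
a $D$-tree with $D^{m-1}$ elements. Call such a prefix rich if it has at least
$M$ extensions in $\cX$. The other prefixes account for at most $MD^{m-1}$
elements of $\cX$, and each rich one for at most $D$. Hence more than
$(m-1)MD^{m-2}$ prefixes are rich. By induction they contain an $M$-tree, and we
extend each of its elements in $M$ ways.
\end{proof}

In the rest of this section we assume Theorem~\ref{Tree}.

\begin{proof}[Proof of Theorem~\ref{Count}]
Take $m=k-2$ and $(h',h'')=(h_1,h_2)$. The set $\cH^m$ is a $|\cH|$-tree and
contains finitely many $C$-trees. So, once $x$ is large, the set $\cX$ to be
bounded contains no $C$-tree, by Theorem~\ref{Tree}(a). Lemma~\ref{prune} gives
$|\cX|\le mC|\cH|^{m-1}$.
\end{proof}

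\begin{proof}[Proof of Theorems~\ref{Main} and~\ref{Primes}]
There are $|\cH|^{k-1}$ tuples with $h_1=h_2$. For each of the other pairs
$(h_1,h_2)$ we apply Theorem~\ref{Count} with $x$ large. This proves
Theorem~\ref{Main}. By Theorem~\ref{Tree}(b) with $m=k$, the prime-admissible
tuples for which $\pi(x;\bh)$ is bounded contain no $C$-tree.
Theorem~\ref{Primes} then follows from Lemma~\ref{prune}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Nested}]
Call $\bh\in\Z^k$ bad if it is admissible and $B(x;\bh)<x/(\log x)^C$ for all
large $x$. By downward induction, call a sequence of length $i<k$ bad if it has
at least $C$ bad extensions of length $i+1$. If a pair $h_1\ne h_2$ were bad,
its bad extensions of length $k$ would contain a $C$-tree, contrary to
Theorem~\ref{Tree}(a).

When $(h_1,\dots,h_{i-1})$ is not bad, let $\cF(h_1,\dots,h_{i-1})$ be the set
of those $h_i$ for which $(h_1,\dots,h_i)$ is bad. It has fewer than $C$
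elements. Otherwise let this set be empty. For a tuple as in the theorem, none
of the prefixes of length $2,3,\dots,k$ is bad, which is the assertion.
\end{proof}

\section{The local conditions}

An admissible tuple may force some $n+h_i$ to be divisible by a prime power. The
next lemma bounds this effect in terms of $k$ alone.

\begin{lem}\label{local}
Suppose that $n\in\Z_p$ satisfies $n+h_i\in\gE_p$ for $1\le i\le k$. Then the
set of $n'\equiv n[p]$ with the same property has measure at least $p^{-4k-4}$.
\end{lem}

\begin{proof}
The set $\gE_p$ contains the even powers of $p$ and is stable under
multiplication by $1+p^2\Z_p$. One of the $k+1$ blocks $\{4j,\dots,4j+3\}$, with
$0\le j\le k$, contains none of the valuations $v_p(n+h_i)$. Put $e=4j+2$ and
take any $n'\in n+p^e+p^{e+2}\Z_p$. If $v_p(n+h_i)\le e-3$, then
$n'+h_i\in(n+h_i)(1+p^3\Z_p)$. Otherwise $v_p(n+h_i)\ge e+2$, and
$n'+h_i\in p^e(1+p^2\Z_p)$. In both cases $n'+h_i\in\gE_p$. These $n'$ have
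measure $p^{-e-2}\ge p^{-4k-4}$.
\end{proof}

Let $w\ge3$. A \emph{$w$-form} is a polynomial $L(t)=at+b$, with $a$ and $b$
coprime positive integers, such that $4|a$, $b\equiv1[4]$, and the prime factors
of $a$ are exactly the primes up to~$w$. Two polynomials $at+b$ and $a't+b'$ are
\emph{separated} if $ab'-a'b$ is non-zero and has no prime factor above~$w$. No
prime $p>w$ then divides both of their values at the same point.

\begin{lem}\label{normal}
Let $\cV$ be a finite set of integers and let $w\ge3+2\max_{h\in\cV}|h|$.
Suppose that, for each $p\le w$, we are given $n_p\in\Z_p$ with $n_p+h\in\gE_p$
for all $h\in\cV$. Then there are positive integers $W$ and $n_0$, elements
$s_h\in\gE$ and pairwise separated $w$-forms $L_h$ such that
\begin{equation*}
  Wt+n_0+h=s_hL_h(t)\qquad(h\in\cV).
\end{equation*}
The prime factors of $W$ are the primes up to $w$. If $0\notin\cV$ and all the
$n_p$ are units, then $(n_0,W)=1$ and $Wt+n_0$ is separated from every $L_h$.
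\end{lem}

\begin{proof}
Put $e_p=2+\max_hv_p(n_p+h)$ and
\begin{equation}\label{defs}
  W=\prod_{p\le w}p^{e_p},\qquad s_h=\prod_{p\le w}p^{v_p(n_p+h)}.
\end{equation}
Choose $n_0>w$ with $n_0\equiv n_p[p^{e_p}]$ for all $p\le w$. The primes
$\equiv3[4]$ divide $s_h$ to even powers, so $s_h\in\gE$ and the odd part of
$s_h$ is $\equiv1[4]$. The odd part of $n_0+h$ is also $\equiv1[4]$. Thus
$(n_0+h)/s_h$ is prime to $W$ and is $\equiv1[4]$, while $W/s_h$ is divisible by
$p^2$ for each $p\le w$. Hence $L_h$ is a $w$-form. The determinant of $L_h$ and
$L_{h'}$ is $W(h'-h)/(s_hs_{h'})$, and that of $Wt+n_0$ and $L_h$ is $Wh/s_h$.
The remaining assertions follow.
\end{proof}

\section{Pair correlations in arithmetic progressions}

Let $\rho(m)=\sum_{d|m}\chi(d)$, so that $4\rho(m)$ is the number of
representations of $m$ as a sum of two squares. We have $\rho=\prod_p\rho_p$,
where
\begin{equation*}
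  \rho_p(m)=\sum_{0\le j\le v_p(m)}\chi(p)^j\ge0.
\end{equation*}
We also set
\begin{equation*}
  \sigma_p(m)=\Bigl(1-\frac{\chi(p)}p\Bigr)\rho_p(m),\qquad
  c_w=\frac\pi2\prod_{p\le w}\Bigl(1-\frac{\chi(p)}p\Bigr).
\end{equation*}
The next lemma is the main theorem of \cite{Tolev}. It is trivial when $Q>X$.

\begin{lem}\label{Tolev}
Let $N(c,Q)$ be the number of solutions of $\alpha^2+\beta^2\equiv c[Q]$ with
$\alpha,\beta$ modulo $Q$. For $X\ge1$, we have
\begin{equation*}
  4\sum_{\substack{m\le X\\ m\equiv c[Q]}}\rho(m)=\pi\frac{N(c,Q)}{Q^2}X
  +\Ocal\bigl((Q^{1/2}+X^{1/3})(c,Q)^{1/2}\tau(Q)^4(\log2X)^4\bigr),
\end{equation*}
where $\tau$ is the divisor function.
\end{lem}

Let us rewrite the main term. For odd $p$, the image of Haar measure on $\Z_p^2$
under $\alpha^2+\beta^2$ is invariant under units, as each unit is the norm of a
unit of $\Z_p[i]$. The mass it gives to $\{v_p=\ell\}$ is
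$(\ell+1)(1-1/p)^2p^{-\ell}$ when $p\equiv1[4]$. When $p\equiv3[4]$, this mass
is $(1-p^{-2})p^{-\ell}$ for even $\ell$ and $0$ for odd $\ell$. So the image
measure has density $\sigma_p$, and in particular
\begin{equation}\label{mass}
  \int_{\Z_p}\sigma_p(m)\,dm=1.
\end{equation}
The units of $\Z_2[i]$ have measure $1/2$ and their norms fill $1+4\Z_2$, so
$N(c,2^j)=2^{j+1}$ for $c\equiv1[4]$ and $j\ge2$.

Now let $L(t)=at+b$ be a $w$-form, let $d\le x$ have no prime factor $\le w$,
and let $I\subset(0,x]$ be an interval. Lemma~\ref{Tolev} with $Q=ad$ gives
\begin{multline}\label{oneform}
  \sum_{\substack{t\in I\\ t\equiv c[d]}}\rho(L(t))
  =c_w|I|\prod_{p>w}\int_{c+d\Z_p}\sigma_p(L(t))\,dt\\
  +\Ocal_{L,\ve}\bigl((d^{1/2}+x^{1/3})(L(c),d)^{1/2}x^\ve\bigr).
\end{multline}

We need the same for two forms. This is a variant of Estermann's formula and of
the estimates in \cite[Section 5]{McGrath}. We prove it in the form we shall
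use.

\begin{lem}\label{pairs}
Let $J$ be a set of at most two separated $w$-forms. For $p>w$, let $\nu_p$ be
the measure on $\Z_p$ with density $\prod_{L\in J}\sigma_p(L(t))$. Uniformly for
$c\in\Z$ and for $q\le x^{1/20}$ with no prime factor $\le w$, we have
\begin{equation*}
  \sum_{\substack{1\le t\le x\\ t\equiv c[q]}}\ \prod_{L\in J}\rho(L(t))
  =c_w^{|J|}x\prod_{p>w}\nu_p(c+q\Z_p)+\Ocal_J(x^{7/8}).
\end{equation*}
Moreover $\nu_p(\Z_p)$ equals $1$ when $|J|\le1$, and $1-p^{-2}$ when $|J|=2$.
\end{lem}

\begin{proof}
The case $J=\emptyset$ is trivial, and the case $|J|=1$ follows from
\eqref{mass} and \eqref{oneform}. Let $J=\{L,L'\}$. Since a prime $p>w$ never
divides both values, we have $\rho_p(L)\rho_p(L')=\rho_p(L)+\rho_p(L')-1$.
Together with \eqref{mass}, this gives $\nu_p(\Z_p)=1-p^{-2}$.

\proofsubsection{Opening one factor}
When $m\equiv1[4]$, we have $\chi(d)=\chi(m/d)$ for $d|m$. Hence
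\begin{equation*}
  \rho(m)=2\sum_{\substack{d|m\\ d^2\le m}}\chi(d)
  +\Ocal(\mathbf{1}_{m\text{ is a square}}).
\end{equation*}
We use this for $m=L'(t)$. The squares contribute $\Ocal(x^{1/2+\ve})$. Only
integers $d\ll\sqrt x$ with no prime factor $\le w$ occur. For each of them, the
conditions $t\equiv c[q]$ and $d|L'(t)$ are either incompatible or define one
class $c'$ modulo the least common multiple $[d,q]$. In the latter case $L(c')$
is prime to $d$, so the greatest common divisor of $L(c')$ and $[d,q]$
divides~$q$. We apply \eqref{oneform} on the interval where $L'(t)\ge d^2$. The
errors add up to
\begin{equation*}
  \ll x^{1/2}\bigl(x^{1/4}q^{1/2}+x^{1/3}\bigr)q^{1/2}x^\ve\ll x^{7/8},
\end{equation*}
and the main terms add up to
\begin{equation}\label{mainterm}
  2c_w\int_0^x\sum_{d\le\sqrt{L'(t)}}\chi(d)\beta(d)\,dt,
  \qquad \beta(d)=\prod_p\beta_p(v_p(d)).
\end{equation}
Here $\beta_p(j)=\mathbf{1}_{j=0}$ for $p\le w$, while for $p>w$
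\begin{equation*}
  \beta_p(j)=\int_{c+q\Z_p}\mathbf{1}_{p^j|L'(t)}\,\sigma_p(L(t))\,dt.
\end{equation*}

\proofsubsection{Completing the sum}
Let $p>w$. We have $\beta_p(0)\le1$, and $p^j\beta_p(j)\le1-\chi(p)/p$ for
$j\ge1$, with equality in both when $p\nmid q$. For all $p$ put
$\psi_p(j)=p^j\beta_p(j)-p^{j-1}\beta_p(j-1)$, with $\beta_p(-1)=0$, and let
$\psi(e)=\prod_p\psi_p(v_p(e))$. Then $d\beta(d)=\sum_{e|d}\psi(e)$ and
\begin{equation*}
  \sum_{e\ge1}\frac{|\psi(e)|}{\sqrt e}
  \le\prod_{p\le w}\Bigl(1+\frac1{\sqrt p}\Bigr)
  \prod_{p}\Bigl(1+\frac1{p^{3/2}}\Bigr)
  \prod_{p|q}\Bigl(1+\frac2{\sqrt p-1}\Bigr)\ll x^\ve.
\end{equation*}
As $\sum_{f\le Y}\chi(f)/f=\pi/4+\Ocal(Y^{-1/2})$ for all $Y>0$, we obtain
\begin{equation*}
  \sum_{d\le D}\chi(d)\beta(d)
  =\frac\pi4\sum_{e\ge1}\frac{\chi(e)\psi(e)}e+\Ocal(x^\ve D^{-1/2}).
\end{equation*}
The Euler factor of the last series at $p$ is
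$(1-\chi(p)/p)\sum_j\chi(p)^j\beta_p(j)$. It equals $1-\chi(p)/p$ for $p\le w$
and $\nu_p(c+q\Z_p)$ for $p>w$. Inserting this in \eqref{mainterm} gives the
stated main term, with an error $\Ocal(x^{3/4+\ve})$.
\end{proof}

\section{A sieve of varying dimension}

We shall sift very many forms by small primes and few forms by larger ones. The
following fundamental lemma is adapted to this. Its proof is the Brun--Hooley
sieve of \cite{HooleySieve,FordHalberstam}, with fractional weights allowed.

\begin{lem}\label{sieve}
For every $A\ge1$ there is an $\eta=\eta(A)\in(0,1/400)$ with the following
property. Let $x\ge2$, $u\ge1/\eta$, and let $\cP$ be a set of primes
$\le x^{1/u}$. Let $(a_t)$ be a finite sequence of non-negative reals, and let
$\xi_p(t)\in[0,1]$ for $p\in\cP$. Let $X\ge0$, and let $g$ be multiplicative,
with $0\le g(p)\le1/2$ and
\begin{equation}\label{budget}
  \sum_{p\in\cP}g(p)\log p\le\eta\log x.
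\end{equation}
For $d$ a product of distinct primes of $\cP$, define $R_d$ by
$\sum_ta_t\prod_{p|d}\xi_p(t)=Xg(d)+R_d$. Then
\begin{equation*}
  \sum_ta_t\prod_{p\in\cP}(1-\xi_p(t))
  =X\bigl(1+\Ocal^*(2^{-Au})\bigr)\prod_{p\in\cP}(1-g(p))
  +\Ocal^*\Bigl(\sum_{d\le x^{1/40}}|R_d|\Bigr).
\end{equation*}
\end{lem}

\begin{proof}
Put $\Theta=2^{400(A+1)}$, $\eta=1/(400(\Theta+2))$ and $y=x^{1/u}$. For
$j\ge0$ let
\begin{equation*}
  \cP_j=\cP\cap\bigl(y^{2^{-j-1}},y^{2^{-j}}\bigr],\qquad
  \lambda_j=\sum_{p\in\cP_j}g(p),
\end{equation*}
and let $\ell_j$ be the least odd integer $\ge(\Theta+2)\lambda_j+(j+1)u/400$.
By \eqref{budget} we have $\sum_j2^{-j}\lambda_j\le2\eta u$, whence
\begin{equation}\label{level}
  \sum_{j\ge0}2^{-j}\ell_j\le\frac u{200}+\frac u{100}+4\le\frac u{40}.
\end{equation}

\proofsubsection{The sieve inequalities}
Let $e_{i,j}$ be the $i$-th elementary symmetric function of the $\xi_p$ with
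$p\in\cP_j$, and set
\begin{equation*}
  \Pi_j=\prod_{p\in\cP_j}(1-\xi_p),\qquad
  U_j=\sum_{0\le i<\ell_j}(-1)^ie_{i,j},\qquad D_j=e_{\ell_j,j}.
\end{equation*}
Bonferroni's inequalities read $0\le\Pi_j\le U_j\le\Pi_j+D_j$. They extend from
$\xi_p\in\{0,1\}$ to $\xi_p\in[0,1]$, because all the terms are affine in each
$\xi_p$. By telescoping,
\begin{equation}\label{BH}
  \prod_jU_j-\sum_jD_j\prod_{i\ne j}U_i\le\prod_j\Pi_j\le\prod_jU_j.
\end{equation}
On either side of \eqref{BH}, each monomial $\prod_{p|d}\xi_p$ occurs at most
once, with coefficient $\pm1$, and has $d\le x^{1/40}$ by \eqref{level}. We
multiply by $a_t$ and sum over~$t$. Up to the stated remainder, this amounts to
replacing $\xi_p$ by $g(p)$ and multiplying by~$X$.

\proofsubsection{The main terms}
From now on $\Pi_j$, $U_j$ and $D_j$ are evaluated at $\xi_p=g(p)$. We have
$\Pi_j\ge e^{-2\lambda_j}$ and
$D_j\le\lambda_j^{\ell_j}/\ell_j!\le\Theta^{-\ell_j}e^{\Theta\lambda_j}$. Hence
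\begin{equation*}
  \Delta:=\sum_j\frac{D_j}{\Pi_j}\le\sum_{j\ge0}\Theta^{-(j+1)u/400}
  \le2\cdot2^{-(A+1)u}\le\tfrac12 2^{-Au}.
\end{equation*}
The right-hand side of \eqref{BH} is at most
$e^\Delta\prod_j\Pi_j\le(1+2\Delta)\prod_j\Pi_j$. The left-hand side is at least
$(1-\Delta)\prod_jU_j\ge(1-\Delta)\prod_j\Pi_j$. This proves the lemma.
\end{proof}

\section{Pairwise independence on a sifted set}
\label{Sifted}

In this section we fix $A\ge1$, $\eta=\eta(A)$, positive integers $u$ and $K$,
and we put $\delta=2^{-Au}$. We take $w$ large in terms of $A$, $u$ and $K$. Let
$(L_h)_{h\in\cV}$ be pairwise separated $w$-forms.

We distinguish two cases. In the \emph{plain case} we put $\cV^*=\cV$. In the
\emph{prime case} we put $\cV^*=\cV\cup\{*\}$, and we have one more polynomial
$L_*(t)=Wt+n_0$, separated from all the others. Here $W$ and $n_0$ are coprime
positive integers, and the prime factors of $W$ are the primes up to~$w$. In
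both cases we assume that $|\cV^*|\le K$. We are given reals $M(h)\ge1$, with
$M(*)=1$, such that
\begin{equation}\label{condM}
  3\Bigl(2+\sum_{h\in\cV^*}\frac1{M(h)}\Bigr)\le\eta u.
\end{equation}
Finally, $x$ is large in terms of all these data.

Put $y=x^{1/u}$ and $z_h=y^{1/M(h)}$. For $h\in\cV$, let $\cP_h$ be the set of
primes $p\equiv3[4]$ in $(w,z_h]$. Let $\cP_*$ be the set of all primes in
$(w,y]$. Our sifted set is
\begin{equation*}
  \Omega=\{1\le t\le x:\ p\nmid L_h(t)\text{ for all $h\in\cV^*$ and all
  $p\in\cP_h$}\}.
\end{equation*}
Let $\kappa(p)\le K$ be the number of $h\in\cV^*$ with $p\in\cP_h$, and set
\begin{equation}\label{defV}
  V=\prod_{w<p\le y}\Bigl(1-\frac{\kappa(p)}p\Bigr)\gg(\log x)^{-K}.
\end{equation}

Next we damp the function $\rho$. When $p\equiv1[4]$, let $\theta_p(m)$ be $1$,
$1/2$ or $0$ according as $v_p(m)$ is $0$, $1$ or at least $2$. When
$p\equiv3[4]$, let $\theta_p=1$. For $h\in\cV$ we define
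\begin{gather*}
  G_h(t)=\rho(L_h(t))\prod_{w<p\le y}\theta_p(L_h(t)),\\
  \mu_h=c_w\prod_{\substack{w<p\le y\\ p\equiv1[4]}}\Bigl(1-\frac1p\Bigr)
  \prod_{p\in\cP_h}\Bigl(1+\frac1p\Bigr).
\end{gather*}
We have $\rho_p\theta_p\le1$. Moreover $L_h(t)<y^{u+1}$ for $t\le x$, so
$L_h(t)$ has at most $u$ prime factors above $y$, counted with multiplicity.
Therefore
\begin{equation}\label{boundG}
  0\le G_h(t)\le2^u\,\mathbf{1}_{L_h(t)\in\gE}.
\end{equation}
By Mertens' theorem modulo $4$, as $x\to\infty$,
\begin{equation}\label{limmu}
  \mu_h=\frac\pi2\prod_{p\le y}\Bigl(1-\frac{\chi(p)}p\Bigr)
  \prod_{\substack{z_h<p\le y\\ p\equiv3[4]}}\Bigl(1+\frac1p\Bigr)^{-1}
  \longrightarrow\frac2{\sqrt{M(h)}}.
\end{equation}

\begin{lem}\label{moments}
For $J\subset\cV$ with $|J|\le2$, we have
\begin{equation*}
  \sum_{t\in\Omega}\ \prod_{h\in J}\frac{G_h(t)}{\mu_h}
  =xV\bigl(1+\Ocal^*(3\delta)\bigr).
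\end{equation*}
\end{lem}

\begin{proof}
We apply Lemma~\ref{sieve} to the primes of $(w,y]$, with
$a_t=\prod_{h\in J}\rho(L_h(t))$ for $1\le t\le x$ and
\begin{equation*}
  1-\xi_p(t)=\prod_{\substack{h\in\cV^*\\ p\in\cP_h}}\mathbf{1}_{p\nmid L_h(t)}
  \prod_{h\in J}\theta_p(L_h(t)).
\end{equation*}
The sifted sum is then $\sum_{t\in\Omega}\prod_{h\in J}G_h(t)$.

\proofsubsection{Checking the hypotheses}
Let $\nu_p$ be the measure of Lemma~\ref{pairs} for the forms $L_h$, $h\in J$,
and take
\begin{equation*}
  X=c_w^{|J|}x\prod_{p>w}\nu_p(\Z_p),\qquad
  g(p)=\frac1{\nu_p(\Z_p)}\int_{\Z_p}\xi_p\,d\nu_p.
\end{equation*}
The function $\xi_p$ has period $p^2$. So Lemma~\ref{pairs} with $q=d^2$ gives
$R_d\ll d^2x^{7/8}$ for $d\le x^{1/40}$, and these remainders add up to
$\Ocal(x^{19/20})$.

The function $\xi_p$ is supported on at most $\kappa(p)+2$ classes modulo $p$.
The integral of $\sigma_p$ over one class is at most $2/p$. When $|J|=2$, at
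least one of the two factors of the density of $\nu_p$ equals $1-\chi(p)/p$ on a
given class. Hence $g(p)\le3(\kappa(p)+2)/p$, which is at most $1/2$ as $w$ is
large. Since $\sum_{w<p\le z}(\log p)/p\le\log z$, we get
\begin{equation}\label{checkbudget}
  \sum_{w<p\le y}g(p)\log p
  \le3\Bigl(2+\sum_{h\in\cV^*}\frac1{M(h)}\Bigr)\log y\le\eta\log x
\end{equation}
by \eqref{condM}. This condition also gives $u\ge1/\eta$.

\proofsubsection{The Euler product}
The main term of Lemma~\ref{sieve} is
\begin{equation*}
  c_w^{|J|}x\prod_{p>y}\nu_p(\Z_p)\prod_{w<p\le y}E_p,\qquad
  E_p=\int_{\Z_p}(1-\xi_p)\,d\nu_p.
\end{equation*}
The polynomials $L_h$, $h\in\cV^*$, have distinct roots modulo $p$. When
$p\equiv1[4]$, we have $\rho_p(m)\theta_p(m)=\mathbf{1}_{p^2\nmid m}$, so
\begin{equation*}
  E_p=\Bigl(1-\frac1p\Bigr)^{|J|}
  \Bigl(1-\frac{\kappa(p)}p-\frac{|J|}{p^2}\Bigr).
\end{equation*}
When $p\equiv3[4]$, let $j$ be the number of $h\in J$ with $p\notin\cP_h$. The
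function $\rho_p$ takes the values $0$ and $1$, and it vanishes on a subset of
$p\Z_p$ of measure $1/(p+1)$. Thus
\begin{equation*}
  E_p=\Bigl(1+\frac1p\Bigr)^{|J|}\Bigl(1-\frac{\kappa(p)}p-\frac j{p+1}\Bigr).
\end{equation*}
Up to a factor $1+\Ocal(K/p^2)$, the quotient $E_p/(1-\kappa(p)/p)$ is therefore
$(1-1/p)^{|J|}$ in the first case and $(1+1/p)^{|J|-j}$ in the second. So the
main term is
\begin{equation*}
  xV\bigl(1+\Ocal(K/w)\bigr)\prod_{h\in J}\mu_h,
\end{equation*}
with an absolute implied constant. This last error is $\Ocal^*(\delta)$ by our
choice of~$w$. The remainder $\Ocal(x^{19/20})$ is negligible by \eqref{defV}
and \eqref{limmu}.
\end{proof}

We deduce that a large bin rarely misses $\gE$.

\begin{lem}\label{bin}
Let $\cM\subset\cV$ be non-empty, with $M(h)\le M$ for all $h\in\cM$. The number
of $t\in\Omega$ such that $L_h(t)\notin\gE$ for every $h\in\cM$ is at most
\begin{equation*}
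  xV\Bigl(12\delta+\frac{2^{u+1}\sqrt M}{|\cM|}\Bigr).
\end{equation*}
\end{lem}

\begin{proof}
For such a $t$, all the $G_h(t)$ with $h\in\cM$ vanish. So their number is at
most
\begin{equation*}
  \sum_{t\in\Omega}\Bigl(1-\frac1{|\cM|}\sum_{h\in\cM}
  \frac{G_h(t)}{\mu_h}\Bigr)^2.
\end{equation*}
We expand the square and use Lemma~\ref{moments}. The constant, linear and
off-diagonal terms together contribute at most
\begin{equation*}
  xV\bigl((1+3\delta)-2(1-3\delta)+(1+3\delta)\bigr)=12\delta xV.
\end{equation*}
By \eqref{boundG} and \eqref{limmu}, we have $G_h/\mu_h\le2^u\sqrt M$. So the
diagonal terms contribute at most $(1+3\delta)xV2^u\sqrt M/|\cM|$.
\end{proof}

The event at the root of the tree is not too rare.

\begin{lem}\label{root}
\begin{enumerate}
\item[(a)] If $h'\ne h''$ are in $\cV$ and $M(h')=M(h'')=1$, then at least
$4^{-u}xV$ elements $t\in\Omega$ have $L_{h'}(t)\in\gE$ and $L_{h''}(t)\in\gE$.
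\item[(b)] In the prime case, $L_*(t)$ is prime for at least $4^{-u}xV$ elements
$t\in\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Under the hypotheses of (a), Lemma~\ref{moments} and \eqref{limmu} give
$\sum_{t\in\Omega}G_{h'}(t)G_{h''}(t)\ge xV$. We conclude by \eqref{boundG}.

For (b), we apply Lemma~\ref{sieve} with $a_t$ the characteristic function of
those $1\le t\le x$ for which $L_*(t)$ is prime. For $w<p\le y$, we let
$\xi_p(t)=1$ if $p|L_h(t)$ for some $h\in\cV$ with $p\in\cP_h$, and $\xi_p(t)=0$
otherwise. This selects $\kappa(p)-1$ classes modulo $p$, on which $L_*$ does
not vanish. We take
\begin{equation*}
  X=\frac{\operatorname{li}(Wx)}{\varphi(W)},\qquad
  g(p)=\frac{\kappa(p)-1}{p-1}\le\frac{\kappa(p)}p,
\end{equation*}
so that \eqref{checkbudget} holds again. We have
$|R_d|\ll K^{\omega(d)}(1+E(d))$, where $\omega(d)$ is the number of prime
factors of $d$ and
\begin{equation*}
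  E(d)=\max_{(c,Wd)=1}\Bigl|\#\{p\le Wx:\ p\equiv c[Wd]\}
  -\frac{\operatorname{li}(Wx)}{\varphi(Wd)}\Bigr|.
\end{equation*}
The Bombieri--Vinogradov theorem \cite[Theorem 17.1]{IK} gives
$\sum_{d\le x^{1/40}}E(d)\ll x/(\log x)^{A'}$ for every fixed $A'$. By the
Cauchy--Schwarz inequality and the trivial bound $E(d)\ll x/\varphi(d)$, the
same is true of $\sum_{d\le x^{1/40}}|R_d|$. This sum is therefore $o(xV)$. The
main term is
\begin{equation*}
  X\prod_{w<p\le y}\frac{p-\kappa(p)}{p-1}
  \sim\frac{xV}{\log x}\prod_{p\le y}\Bigl(1-\frac1p\Bigr)^{-1}
  \sim\frac{e^\gamma}u\,xV,
\end{equation*}
where $\gamma$ is Euler's constant. Every $t$ counted lies in $\Omega$, except
for at most $y$ values with $L_*(t)\le y$. As
$(1-\delta)e^\gamma/u>4^{-u}$, the proof is complete.
\end{proof}

\section{Walking down the tree. Proof of Theorem~\ref{Tree}}
\label{ProofTree}

\begin{proof}[Proof of Theorem~\ref{Tree}]
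We treat (a) and (b) together.

\proofsubsection{Choice of the parameters}
Put $A=4^m+3$, $\eta=\eta(A)$ and $u=\lceil3(m+4)/\eta\rceil$. Define
\begin{equation*}
  M_0=1,\qquad M_i=2^{8u}M_{i-1}^4,\qquad K_i=M_i/M_{i-1}\qquad(1\le i\le m).
\end{equation*}
Then $M_i=2^{8u(4^i-1)/3}$, so $M_{m-1}\le2^{4^mu}$. With $\delta=2^{-Au}$, we
obtain
\begin{equation}\label{sizes}
  \delta M_{i-1}\le2^{-3u},\qquad
  \frac{M_{i-1}\sqrt{M_i}}{K_i}=2^{-4u}\qquad(1\le i\le m).
\end{equation}
Set $K=2+M_1+\dots+M_m$ and $\Gamma=\prod_{p\le K}p^{4m+12}$. Let $C$ be an
integer larger than both $K$ and $m\Gamma M_m$. All these numbers depend on $m$
only.

\proofsubsection{Making the shifts compatible}
Let $\cT$ be a $C$-tree as in the theorem. Say that a point
$(n_p)\in\prod_{p\le K}\Z_p$ suits $\bh\in\cT$ if, for every $p\le K$, we have
$n_p+h_i\in\gE_p$ for all $i$, and moreover $n_p+h',n_p+h''\in\gE_p$ in
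case~(a), or $n_p$ is a unit in case~(b). By Lemma~\ref{local}, the points that
suit a given $\bh$ have measure at least $1/\Gamma$. Hence some point suits at
least $C^m/\Gamma>mM_mC^{m-1}$ elements of $\cT$. We fix such a point. By
Lemma~\ref{prune}, these elements contain an $M_m$-tree, and so a tree $\cT'$ of
type $(K_1,\dots,K_m)$.

The tree $\cT'$ has $M_{i-1}$ bins of depth $i$, one for each prefix of length
$i-1$, and each has $K_i$ elements. Let $\cV$ be the union of all the bins. In
case (a) we add $h'$ and $h''$ to it, with depth~$0$. Then $|\cV|\le K$, and
$|\cV|\le K-2$ in case (b). So, for each prime $p>K$, we can choose $n_p$ such
that all the $n_p+h$ with $h\in\cV$ are units, as is $n_p$ itself in case~(b).
Units lie in $\gE_p$ when $p$ is odd.

We now take $w$ large and apply Lemma~\ref{normal}. It provides $W$, $n_0$ and
the forms $L_h$. In case (b) we also put $L_*(t)=Wt+n_0$.

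\proofsubsection{Sifting}
For $h\in\cV$, let $M(h)=M_i$, where $i$ is the least depth at which $h$ occurs.
At most $M_i$ integers occur at depth $i\ge1$. Hence
$\sum_{h\in\cV^*}1/M(h)\le m+2$, and \eqref{condM} holds. We are thus in the
setting of Section~\ref{Sifted}: the plain case for (a), the prime case for~(b).

Say that a bin fails at $t$ if none of its elements $h$ has $L_h(t)\in\gE$. In a
bin of depth $i$, we have $M(h)\le M_i$. By Lemma~\ref{bin} and \eqref{sizes},
the number of $t\in\Omega$ at which some bin fails is at most
\begin{equation*}
  xV\sum_{i=1}^mM_{i-1}\Bigl(12\delta+\frac{2^{u+1}\sqrt{M_i}}{K_i}\Bigr)
  \le14m\,2^{-3u}xV\le\tfrac12 4^{-u}xV,
\end{equation*}
since $2^u\ge28m$. So there are at least $\frac12 4^{-u}xV$ elements
$t\in\Omega$ that have the property of Lemma~\ref{root} and at which no bin
fails.

\proofsubsection{Conclusion}
Take such a $t$ and put $n=Wt+n_0$. Recall that $n+h=s_hL_h(t)$ with
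$s_h\in\gE$, and that $\gE$ is closed under multiplication. Thus
$n+h',n+h''\in\gE$ in case (a), and $n$ is prime in case~(b). The bin of depth
$1$ contains an $h_1$ with $n+h_1\in\gE$. The bin that follows $h_1$ contains an
$h_2$ with $n+h_2\in\gE$. After $m$ such steps we reach an $\bh\in\cT'$ with
$n+h_i\in\gE$ for all~$i$.

As $|\cT'|=M_m$, some $\bh\in\cT'$ is reached by at least $4^{-u}xV/(2M_m)$
integers $n\le Wx+n_0$. Given a large $x'$, we choose $x=(x'-n_0)/W$. By
\eqref{defV}, this number is $\gg x'/(\log x')^K$, with a constant independent
of~$x'$. Since $C>K$, it exceeds $x'/(\log x')^C$ once $x'$ is large enough.
\end{proof}

\section{Odd sums of two coprime squares}
\label{Primitive}

The set $\gB$ of \cite{RV} consists of the positive integers all of whose prime
factors are $\equiv1[4]$. Its local sets are $\gB_2=1+4\Z_2$, then
$\gB_p=\Z_p^\times$ for $p\equiv3[4]$, and $\gB_p=\gE_p$ for $p\equiv1[4]$.

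\begin{thm}
Theorems~\ref{Main}--\ref{Tree} remain true when $\gE$ and $\gE_p$ are replaced
by $\gB$ and $\gB_p$ in all the definitions.
\end{thm}

\begin{proof}
It suffices to treat Theorem~\ref{Tree}. Lemma~\ref{local} holds for $\gB_p$: it
is unchanged when $p\equiv1[4]$, and otherwise membership in $\gB_p$ depends
only on the class modulo $p^2$. Units lie in $\gB_p$ for odd $p$, and
$\gB_p\subset\gE_p$. So Section~\ref{ProofTree} applies, and \eqref{defs} now
gives $s_h\in\gB$.

If $t\in\Omega$ and $L_h(t)\in\gE\setminus\gB$, then $p^2|L_h(t)$ for some prime
$p>z_h$. This happens for $\Ocal(x/z_h+\sqrt x)=o(xV)$ values of~$t$. We discard
these values, for every $h\in\cV$, before walking down the tree.
\end{proof}

\end{document}
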